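\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\C}{\mathcal C}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\rk}{rk}
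\DeclareMathOperator{\Thin}{Thin}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\im}{Im}

\title{Averaging over balls in Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Hardy--Littlewood problem for the Teichm\"uller metric: the centered maximal operator is of weak type $(1,1)$, both on the Teichm\"uller space of any finite-type surface and on its mapping class group. We also find, up to multiplicative constants, the norm on every $L^p$ of the average over balls of radius $R$. On $L^2$ it is $R^{h/2}e^{-hR/2}$, where $h$ is the real dimension of Teichm\"uller space. Consequently the mapping class group has radial rapid decay for Teichm\"uller length, with optimal exponent $(h+1)/2$. Along the way we show that a ball of radius $R\ge1$ has volume comparable to $e^{hR}$, however thin its center. The proofs rest on the convexity of extremal length with respect to coarse medians, and on a vector-valued distance whose coordinates behave like the singular values of a matrix.
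\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Hardy--Littlewood problem}
Our aim is to determine how averaging over large balls acts on functions on Teichm\"uller space. On any metric measure space one has the averaging operators and the centered maximal operator
\[A_Rf(x)=\frac1{\vol B(x,R)}\int_{B(x,R)}f,\qquad Mf=\sup_{R>0}A_R|f|.\]
The Hardy--Littlewood problem, in the formulation of Fujiwara and Nevo \cite{FN}, asks when $M$ is of \emph{weak type $(1,1)$}, that is, when $\vol\{Mf>t\}\le C\|f\|_1/t$ for all $f$ and $t$. In $\R^n$ this follows from volume doubling. Under exponential volume growth there is no such general argument, and the inequality can fail, as it does in Sol \cite{Fuj}. For symmetric spaces of noncompact type, Clerc and Stein \cite{CS} proved that $M$ is bounded on $L^p$ for $p>1$, and Str\"omberg \cite{Str} proved the weak type inequality. It also holds for regular trees \cite{RT,NT} and for hyperbolic groups \cite{FN}. For lattices in semisimple Lie groups with the metric induced from the symmetric space, Fujiwara and Nevo obtain a weaker inequality, for functions in $L(\log L)^c$, from the property of radial rapid decay.

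We treat the problem in Teichm\"uller geometry. Let $S$ be a connected orientable surface of genus $g$ with $n$ punctures, and suppose that $\xi=3g-3+n$ is positive. Put $h=2\xi$. We give the Teichm\"uller space $\T=\T(S)$ the Teichm\"uller metric $d$ and its $h$--dimensional Hausdorff measure $\vol$. (See \cite{DDM} for the comparison with the other usual volumes.) We also fix $o\in\T$ and give the mapping class group $\Mod(S)$ the counting measure and the left-invariant pseudometric defined by the length $|\phi|=d(o,\phi o)$.

For $\xi\ge2$ the space $\T$ is not homogeneous, nonpositively curved or Gromov hyperbolic, and it has no cocompact group of isometries. Even the denominator in the definition of $A_R$ is delicate. The basic estimates are these.

\begin{theorem}[Athreya--Bufetov--Eskin--Mirzakhani \cite{ABEM}, Eskin--Mirzakhani \cite{EM}]\label{thm:known}
Let $S$ be closed. The number of $\phi\in\Mod(S)$ with $|\phi|\le R$ is asymptotic to a constant multiple of $e^{hR}$. For each $\delta>0$ there is $C_\delta$ such that every ball of radius $R$ in $\T$ contains at most $C_\delta e^{(h+\delta)R}$ points of a fixed net.
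\end{theorem}

Our main result is the analog of Str\"omberg's theorem.

\begin{theorem}\label{thm:main}
The maximal operator $M$ is of weak type $(1,1)$ on $\T(S)$ and on $\Mod(S)$. Hence it is bounded on $L^p$ for all $1<p\le\infty$.
\end{theorem}

We also obtain sharp bounds for the individual averages. Write $a\lesssim b$ if $a\le Cb$ for a constant $C$ depending only on $S$ (and on $o$, when the group is involved), and $a\asymp b$ if $a\lesssim b\lesssim a$. Let $p'$ be the exponent conjugate to $p$.

\begin{theorem}\label{thm:norms}
On $\T(S)$ and on $\Mod(S)$, every ball of radius $R\ge1$ has volume $\asymp e^{hR}$, and
\[\|A_R\|_{2\to2}\asymp R^{\xi}e^{-hR/2},\qquad
\|A_R\|_{p\to p}\asymp e^{-hR/\max\{p,p'\}}\quad(1\le p\le\infty,\ p\ne2).\]
The constants in the last estimate may depend on $p$.
\end{theorem}

The first assertion removes the $\delta$ from Theorem~\ref{thm:known}. The others say that averages on $\T$ have the same norms, up to constants, as averages on a product of $\xi$ hyperbolic planes with the sup metric. The nearest spectral estimate we know is that of Ma \cite{Ma}, who showed that the Harish-Chandra function of the boundary representation is comparable to $|\phi|e^{-h|\phi|/2}$ for typical $\phi$. The larger power $R^\xi$ in Theorem~\ref{thm:norms} is produced by atypical elements.

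Behrstock and Minsky \cite{BM} proved that $\Mod(S)$ has rapid decay for word length. For Teichm\"uller length rapid decay is false, because a Dehn twist generates an amenable subgroup of exponential growth. Its radial form, which is strictly weaker in general \cite{BPP}, does hold. Fix a large constant $w$, and call a function on $\Mod(S)$ \emph{radial} if it depends only on the integer-valued length $\lceil|\phi|/w\rceil$.

\begin{corollary}\label{cor:rrd}
If $f$ is radial and supported in the ball of radius $R\ge1$ about the identity, then convolution by $f$ has norm $\lesssim R^{\xi+1/2}\|f\|_2$ on $\ell^2(\Mod(S))$. The exponent $\xi+\frac12$ cannot be lowered.
\end{corollary}

\subsection{Heuristics and obstacles}
Here is how one bounds $\|A_R\|_{2\to2}$ on a tree whose balls grow like $e^{hR}$. Sort the pairs $x,y$ with $d(x,y)\le R$ by the median $m$ of $o,x,y$. A given $x$ uses about $R$ medians. Since $d(x,m)+d(m,y)\le R$, the pairs with given $m$ and given $d(x,m)$ lie in a product set with about $e^{hR}$ elements. Cauchy--Schwarz now bounds the norm of the unnormalized average by $Re^{hR/2}$. Versions of this argument prove rapid decay for many groups \cite{CR,BM}.

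Teichm\"uller space has coarse medians, but distance is far from additive across them. Its thin parts look like products with the sup metric. In such a product the point $m=(m_1,m_2)$ lies between $x=(x_1,m_2)$ and $y=(m_1,y_2)$, and yet all three distances can equal $R$. The naive count of pairs is then $e^{2hR}$, which is useless. One has to exploit the fact that $x$ and $y$ have each moved in only one factor. The distance formula does record this, but its multiplicative error would change the exponent we are trying to compute.

\subsection{A vector-valued distance for Teichm\"uller space}
Say that $m$ lies in the \emph{$k$--interval} $[x,y]_k$ if
\[d_Y(x,m)+d_Y(m,y)\le d_Y(x,y)+2k\]
for every connected subsurface $Y$. Here $d_Y$ is the distance between projections to the curve graph of $Y$, or to a horoball if $Y$ is an annulus. Our first tool is that extremal length is coarsely convex on intervals.

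\begin{theorem}[see \S\ref{sec:convex}]\label{thm:convex}
For each $k$ there is $L\ge1$ such that, whenever $m\in[x,y]_k$,
\[\Ext_m(\lambda)\le L^2\max\{\Ext_x(\lambda),\Ext_y(\lambda)\}\]
for all measured laminations $\lambda$, and hence
\[d(z,m)\le\max\{d(z,x),d(z,y)\}+\log L\qquad\text{for all }z\in\T.\]
\end{theorem}

Lenzhen and Rafi \cite{LR} proved these inequalities for $m$ on the Teichm\"uller geodesic from $x$ to $y$. An interval can contain arbitrarily large $\xi$--dimensional boxes, so most of it may be far from that geodesic.

Our second tool imitates the description of the $j$th singular value of a matrix as its distance to the matrices of rank less than $j$. Let $\rk(m,a)\in\{0,\dots,\xi\}$ be the complexity of the subsurface filled by those $Y$ for which $d_Y(m,a)$ is large, and put
\[r_j(m,x)=\inf\{d(x,a)\mid \rk(m,a)<j\},\qquad 1\le j\le\xi.\]

\begin{theorem}[cf.\ Theorems~\ref{thm:weyl} and \ref{thm:count}]\label{thm:vector}
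If $m$ is a coarse median of $x$, $y$ and a third point, then for each $j$
\[r_j(m,x)+r_{\xi+1-j}(m,y)\le d(x,y)+O(1).\]
For any $m\in\T$, the number of net points $x$ with $r_j(m,x)\le s_j$ for all $j$ is $\lesssim e^{2(s_1+\dots+s_\xi)}$.
\end{theorem}

The idea of weighting Teichm\"uller distances in subsurfaces by their entropies, so as to obtain both a reverse triangle inequality and a count, is due to Dowdall and Masur \cite{DM}. Their \emph{complexity length} $\mathfrak L$ satisfies $\mathfrak L(x,m)+\mathfrak L(m,y)\le(h+\delta)d(x,y)+O_\delta(1)$ on strongly aligned triples, and its balls of radius $r$ contain at most a polynomial times $e^r$ net points. The sum $2\sum_jr_j$ plays the same role, with neither the $\delta$ nor the polynomial. This is what allows us to find the exact power of $R$.

\subsection{Summary of the proof of the upper bounds}
We attach to each net point $y$ a set of measured laminations that are short at $y$, called its shadow. Shadows have definite Thurston measure, and Theorem~\ref{thm:convex} shows that they have bounded overlap. This gives the volume estimate. Applying that estimate to subsurfaces gives the count in Theorem~\ref{thm:vector}, and the argument for trees then yields Theorem~\ref{thm:norms}.

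For Theorem~\ref{thm:main}, we dominate $M$ by the operator with kernel $e^{-hd(x,y)}$. On a tree this is a Green operator, as exploited in \cite{RT}. We do not need to realize it as one. Shadows show that it obeys a weak maximum principle, and Theorem~\ref{thm:norms} shows that it is bounded on $L^2$. These two properties suffice.

\subsection{Questions}
The convexity constant in Theorem~\ref{thm:convex} comes from a compactness argument, and so our constants are not effective.

\begin{question}
How does the weak type $(1,1)$ constant of $\T(S)$ depend on $S$?
\end{question}

One may also take the supremum over all balls that contain a point. On the hyperbolic plane the resulting operator is bounded on $L^p$ exactly when $p>2$.

\begin{question}
Is the uncentered maximal operator on $\T(S)$ bounded on $L^p$ for every $p>2$?
\end{question}

\subsection{Outline}
In \S\ref{sec:lower} we construct the test functions that give the lower bounds. Background is collected in \S\ref{sec:background}. Theorem~\ref{thm:convex} is proved in \S\ref{sec:convex}, and shadows are constructed in \S\ref{sec:shadows}. The two halves of Theorem~\ref{thm:vector} occupy \S\ref{sec:vector} and \S\ref{sec:count}. The main theorems are completed in \S\ref{sec:upper}.

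\section{Lower bounds}\label{sec:lower}

This section uses the notation of \S\ref{sec:background}, and it uses Theorem~\ref{thm:convex} once. Nothing in \S\S\ref{sec:background}--\ref{sec:count} depends on it. We write $\N$ for a fixed net in $\T$, put $\ell_x=\Ext_x^{1/2}$, and let $U_x$ be the set of nonzero measured laminations with $\ell_x\le1$.

\begin{observation}\label{obs:transfer}
We may partition $\T$ into Borel cells of volume $\asymp1$, one for each net point and within distance $1$ of it. There is also a boundedly-many-to-one map $\Mod(S)\to\N$ sending $\phi$ to a point within $1$ of $\phi o$. Consider the volumes of balls and the $L^p$ norms of the operator with kernel $\mathbf 1_{d\le R}$. After changing $R$ by a bounded amount, upper bounds for these on $\N$ pass to $\T$ and to $\Mod(S)$. Lower bounds pass from $\Mod(S)$ to $\N$, and from $\N$ to $\T$.
\end{observation}

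\begin{lemma}\label{lem:vol-lower}
For all $x\in\T$ and $R\ge0$ we have $|\N\cap B(x,R+1)|\gtrsim e^{hR}$.
\end{lemma}
\begin{proof}
By \eqref{eq:flow}, every $\lambda\in e^RU_x$ lies in $U_v$ for some $v\in B(x,R)$, and so in $eU_z$ for some $z\in\N\cap B(x,R+1)$. Now compare Thurston measures using \eqref{eq:unitball}.
\end{proof}

Let $G=\PMod(S)$ be the pure mapping class group. Fix a curve $\alpha$, and let $H$ be its stabilizer in $G$.

\begin{lemma}\label{lem:cosets}
For large $s$, the number of cosets $H\phi$ that contain an element of length at most $s$ is $\gtrsim e^{hs}$. In particular, balls of radius $s$ in $\Mod(S)$ have $\gtrsim e^{hs}$ elements.
\end{lemma}
\begin{proof}
The coset $H\phi$ corresponds to the curve $\phi^{-1}\alpha$. There are $\gtrsim e^{hs}$ curves $\beta\in G\alpha$ with $\ell_o(\beta)\le e^s$, by \cite{Mir}. It suffices to write each of them as $\psi\alpha$ with $\psi\in G$ and $|\psi|\le s+O(1)$.

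Choose $v\in B(o,s)$ with $\ell_v(\beta)\le1$. Let $\sigma$ be the set of curves of hyperbolic length less than $\epsilon_0$ at $v$. None of them crosses $\beta$. In the product region of $\sigma$, change the annular coordinates of $v$ so that each curve of $\sigma$ has length $\epsilon_0$ and, up to bounded error, the same twisting as at $o$. The new point $v'$ lies in a fixed thick part, and $\ell_{v'}(\beta)\lesssim1$. Each projection of $v'$ is boundedly close to that of $o$ or that of $v$. Hence $v'\in[o,v]_k$ for a bounded $k$, and $d(o,v')\le s+O(1)$ by Theorem~\ref{thm:convex}.

Pick $\psi_0\in G$ with $d(\psi_0o,v')\lesssim1$. Then $\psi_0^{-1}\beta$ has bounded length at $o$, so it equals $\psi_1\alpha$ for some $\psi_1$ in a fixed finite subset of $G$. Take $\psi=\psi_0\psi_1$.
\end{proof}

For a finitely supported $f\ge0$ on $G$, put $Q_r(f)=\sum_{|\phi^{-1}\psi|\le r}f(\phi)f(\psi)$.

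\begin{theorem}\label{thm:lower}
For each $\eta\in(0,1)$ and all large $R$ there is a nonzero finitely supported $f\ge0$ on $G$ such that
\[Q_r(f)\gtrsim_\eta R^\xi e^{\xi r}\|f\|_2^2\qquad\text{for all }r\in[\eta R,R].\]
\end{theorem}
\begin{proof}
We induct on $\xi$. Moving $o$ changes distances by a bounded amount, so we may assume that $\alpha$ has length $\epsilon_0$ at $o$. Let $P$ range over the components of $S\setminus\alpha$ that are not pairs of pants. Their complexities sum to $\xi-1$, and there are none if $\xi=1$.

Each $\psi=(\psi_P)\in\prod_P\PMod(P)$ has a lift $\tilde\psi\in H$. After composing with a power of the Dehn twist $D_\alpha$, we may assume that $\tilde\psi o$ and $o$ have the same twisting about $\alpha$ up to bounded error. The map $(k,\psi)\mapsto D_\alpha^k\tilde\psi$ is injective. By Theorem~\ref{thm:product}, the distance between the images of $(k,\psi)$ and $(k',\psi')$ is
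\[\max\Big\{\log^+|k-k'|,\ \max_P|\psi_P^{-1}\psi'_P|\Big\}+O(1).\]
Let $f_P$ be given by the inductive hypothesis, with parameter $\eta/4$. Let $f_0$ be the product of $\mathbf 1_{[0,e^R]}(k)$ and the functions $f_P(\psi_P)$, regarded as a function on $H$. Then
\begin{equation}\label{eq:f0}
Q_r(f_0)\gtrsim_\eta e^r\cdot R^{\xi-1}e^{(\xi-1)r}\|f_0\|_2^2\qquad\text{for }r\in[\eta R/2,R].
\end{equation}

By Lemma~\ref{lem:cosets} we can successively choose, for all integers $s\ge s_0$, sets $\Phi_s\subset G$ of $\asymp e^{hs}$ elements of length at most $s$, so that all the chosen elements lie in different cosets $H\phi$. Define
\[f(\chi\phi)=e^{-\xi s}f_0(\chi)\qquad\text{for }\chi\in H,\ \phi\in\Phi_s,\ s_0\le s\le\eta R/4,\]
and let $f$ vanish elsewhere. Then $\|f\|_2^2\asymp_\eta R\|f_0\|_2^2$. For $r\in[\eta R,R]$, the triangle inequality and \eqref{eq:f0} give
\[Q_r(f)\gtrsim\sum_{s,s'}e^{\xi(s+s')}Q_{r-s-s'}(f_0)\gtrsim_\eta R^2\cdot R^{\xi-1}e^{\xi r}\|f_0\|_2^2.\qedhere\]
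\end{proof}

\section{Background}\label{sec:background}

\subsection{Volumes and nets}\label{sec:nets}
The Bers embedding based at any $x\in\T$ identifies $\T$ with a domain in a normed space lying between the balls of radii $2$ and $6$ about the image of $x$. The metric $d$ is the Kobayashi metric of this domain. So a neighborhood of $x$ of definite size is uniformly bilipschitz to a ball in a normed space of real dimension $h$. Since $\T$ is geodesic, it follows that $\vol B(x,r)\asymp r^h$ for $r$ in any bounded range, uniformly in $x$. We fix a maximal $1$--separated set $\N\subset\T$, the \emph{net}. A set of bounded diameter contains boundedly many net points.

\subsection{Subsurfaces}
A \emph{curve} is an isotopy class of essential simple closed curves. The \emph{pieces} of a multicurve $\sigma$ are the annuli about its curves and those components of $S\setminus\sigma$ that are not pairs of pants. A \emph{domain} is a piece of some multicurve; this includes $S$ itself. A \emph{subsurface} $W$ is a set of pieces of one multicurve, and $\partial W$ denotes the multicurve of their boundary curves. Containment of subsurfaces means containment of their sets of essential curves, where the core of an annulus counts as essential in it. Every family of domains \emph{fills} a unique smallest subsurface containing it \cite[Lemma 2.1]{BKMM}.

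Let $\xi(W)$ be the largest size of a multicurve whose curves are essential in $W$, so that an annulus has complexity $1$. Let $W^\perp$ consist of the pieces of $\partial W$ that are not in $W$. Then
\begin{equation}\label{eq:perp}
\xi(W)+\xi(W^\perp)=\xi.
\end{equation}
Domains $Y,Z$ are \emph{orthogonal} if $Y\subset Z^\perp$, a symmetric relation. If every member of one family of domains is orthogonal to every member of another, then the subsurfaces $W,W'$ that they fill satisfy $W'\subset W^\perp$. Two domains that are neither nested nor orthogonal \emph{overlap}. A multicurve \emph{cuts} $V$ if it cannot be isotoped off $V$. Thus $\partial Y$ cuts $V$ exactly when $Y\subsetneq V$ or $Y$ overlaps $V$.

\subsection{Projections}
For each curve $\alpha$, identify its annular curve graph with $\Z$ up to bounded additive error. A curve $\gamma$ crossing $\alpha$ then has a \emph{twisting} $\tau_\alpha(\gamma)\in\Z$. If $\beta$ and $\gamma$ both cross $\alpha$, then
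\begin{equation}\label{eq:twisting}
i(\beta,\gamma)\ge i(\alpha,\gamma)\big(|\tau_\alpha(\beta)-\tau_\alpha(\gamma)|-O(1)\big).
\end{equation}
Indeed, on a hyperbolic surface where $\alpha$ is very short, each arc of $\gamma$ through the collar of $\alpha$ meets a given such arc of $\beta$ at least $|\tau_\alpha(\beta)-\tau_\alpha(\gamma)|-O(1)$ times; see \cite[\S3]{Min}.

Each $x\in\T$ has a short marking, consisting of a pants decomposition $P_x$ of bounded length and shortest transversals. There are finitely many markings up to the action of $\Mod(S)$. Let $\tau_\alpha(x)$ be the twisting of a curve of the short marking that crosses $\alpha$.

For a nonannular domain $Y$, let $\C(Y)$ be the curve graph. Define $\pi_Y(x)\in\C(Y)$ by taking a curve $\beta\in P_x$ that cuts $Y$ and, unless it already lies in $Y$, surgering an arc of $\beta\cap Y$ with $\partial Y$. For every measured lamination $\lambda$ the construction gives
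\begin{equation}\label{eq:surgery}
i(\pi_Y(x),\lambda)\le2i(\beta,\lambda)+2i(\partial Y,\lambda).
\end{equation}
For the annulus about $\alpha$, let $\C(\alpha)$ be the horoball $\{\im z\ge1\}$ in the hyperbolic plane, and put
\[\pi_\alpha(x)=\tau_\alpha(x)+\sqrt{-1}\,\max\{1,\Ext_x(\alpha)^{-1}\}.\]
A multicurve that cuts a domain is projected in the same way, to height $1$ in the annular case. All choices affect these projections by a bounded amount. We write $d_Y$ for the distance in $\C(Y)$ between projections, and
\[(x|y)^Y_m=\tfrac12\big(d_Y(x,m)+d_Y(m,y)-d_Y(x,y)\big).\]

These projections make $\T$ a hierarchically hyperbolic space. We need the following parts of that statement.

\begin{theorem}[{\cite{Raf,Dur,EMR}; see \cite[Theorem G]{BHS1}}]\label{thm:hhs}
The spaces $\C(Y)$ are uniformly hyperbolic and the maps $\pi_Y$ are uniformly coarsely Lipschitz. There is a constant $E$ such that the following hold for all $x,y\in\T$.
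\begin{enumerate}
\item If $Y$ and $Z$ overlap, then $\min\{d_Y(x,\partial Z),d_Z(x,\partial Y)\}\le E$.
\item If $Y\subsetneq Z$ and $d_Y(x,y)>E$, then every geodesic from $\pi_Z(x)$ to $\pi_Z(y)$ passes within $E$ of $\pi_Z(\partial Y)$.
\item If $d_Y(x,y)\le k$ for all $Y$, then $d(x,y)$ is bounded in terms of $k$.
\end{enumerate}
\end{theorem}

Items (1) and (2) imply that
\begin{equation}\label{eq:boundary}
d_V(x,\partial Y)\le d_V(x,y)+E\qquad\text{if }d_Y(x,y)>2E\text{ and }\partial Y\text{ cuts }V.
\end{equation}
We also use Klarreich's theorem \cite{Kla}. A minimal lamination $\lambda_0$ filling a nonannular domain $Y$ defines a point of $\partial\C(Y)$. A sequence of curves converges to that point if all of its accumulation points in $\mathcal{PML}(Y)$ are supported on $\lambda_0$.

\subsection{Product regions}
Fix a small $\epsilon_0>0$. Let $\Thin(\sigma)$ be the set of points at which every curve of $\sigma$ has hyperbolic length at most $\epsilon_0$. For an annular piece $P$, let $\T(P)$ be a horoball in the hyperbolic plane of curvature $-4$.

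\begin{theorem}[Minsky \cite{Min}]\label{thm:product}
Fenchel--Nielsen coordinates identify $\Thin(\sigma)$ with the product of the spaces $\T(P)$ over the pieces $P$ of $\sigma$. The metric $d$ differs from the sup metric on this product by a bounded additive amount.
\end{theorem}

For $V\subset P$, a point of $\Thin(\sigma)$ and its $P$--coordinate have boundedly close projections to $\C(V)$. If $\sigma$ cuts $V$, then all of $\Thin(\sigma)$ projects boundedly close to $\pi_V(\sigma)$. Conversely, realization \cite[Theorem 3.1]{BHS2} and Theorem~\ref{thm:hhs}(3) give the standard fact that
\begin{equation}\label{eq:nearthin}
d_V(x,\sigma)\le k\text{ for all $V$ cut by $\sigma$}\quad\Longrightarrow\quad d(x,\Thin(\sigma))\lesssim_k1.
\end{equation}

\subsection{Medians and intervals}
Recall that $m\in[x,y]_k$ means that $(x|y)_m^Y\le k$ for all $Y$. By \cite{Bow} or \cite[\S7]{BHS2}, there is a constant $\kappa$ such that any three points have a \emph{median}
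\[\med(x,y,z)\in\N\cap[x,y]_\kappa\cap[y,z]_\kappa\cap[z,x]_\kappa.\]
We choose it symmetrically in its arguments, and put $I(x,y)=[x,y]_{2\kappa}$. The triangle inequality in each $\C(Y)$ shows that
\begin{equation}\label{eq:between}
m\in[x,y]_\kappa\text{ and }z\in[m,y]_\kappa\quad\Longrightarrow\quad z\in I(x,y)\text{ and }m\in I(x,z).
\end{equation}

\begin{lemma}\label{lem:poly}
For all $x,y,z\in\T$ and $r\ge0$ we have $|\N\cap I(x,y)\cap B(z,r)|\lesssim(1+r)^\xi$.
\end{lemma}
\begin{proof}
By \cite[Theorem F]{BHS3}, the hull of $\{x,y\}$ is the image, up to bounded distance, of a CAT(0) cube complex of dimension at most $\xi$ under a uniform quasi-isometry that coarsely preserves medians. Hence $I(x,y)$ lies in a bounded neighborhood of the image of the combinatorial interval between two vertices. That interval embeds isometrically in $\Z^\xi$ by \cite[Theorem 1.14]{BCGNW}.
\end{proof}

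\subsection{Measured laminations}
Let $\ML$ be the space of compactly supported measured laminations. Its Thurston measure $\mu$ is homogeneous of degree $h$. The formulas of Kerckhoff \cite{Ker} and Gardiner--Masur \cite{GM} say that
\begin{equation}\label{eq:kerckhoff}
e^{d(x,y)}=\sup_\beta\frac{\ell_x(\beta)}{\ell_y(\beta)},\qquad \ell_x(\lambda)=\sup_\beta\frac{i(\lambda,\beta)}{\ell_x(\beta)},
\end{equation}
where $\beta$ may range over curves or over nonzero laminations. By following the Teichm\"uller ray from $x$ that shrinks $\lambda$, we find a point $v$ with
\begin{equation}\label{eq:flow}
\ell_v(\lambda)\le1\quad\text{and}\quad d(x,v)=\log^+\ell_x(\lambda).
\end{equation}

A marking with pants decomposition $P$ defines Dehn--Thurston coordinates $(i_\alpha,t_\alpha)_{\alpha\in P}$ \cite{PH}. They identify $\ML$ with $(\R^2/\pm)^\xi$, and $\mu$ with a multiple of Lebesgue measure. Here $i_\alpha=i(\alpha,\cdot)$, and the Dehn twist about $\alpha$ adds $i_\alpha$ to $t_\alpha$ without changing other coordinates. If $i_\alpha=0$, then $|t_\alpha|$ is the weight of $\alpha$. For a weighted curve crossing $\alpha$, the ratio $t_\alpha/i_\alpha$ is its twisting relative to the marking, up to bounded error. In the coordinates of the short marking at $x$, Minsky's estimate \cite[Theorem 4.2]{Min} reads
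\begin{equation}\label{eq:minsky}
\Ext_x(\lambda)\asymp\sum_{\alpha\in P_x}\left(\frac{i_\alpha(\lambda)^2}{\Ext_x(\alpha)}+\Ext_x(\alpha)\,t_\alpha(\lambda)^2\right).
\end{equation}
In particular
\begin{equation}\label{eq:unitball}
\mu(U_x)\asymp1\qquad\text{for all }x\in\T.
\end{equation}

Finally, on the set $\{i(\alpha,\cdot)>0\}$, which has full measure, let $T_\alpha^s$ be the flow that adds $s$ to $t_\alpha$. It preserves $\mu$. For every curve $\beta$,
\begin{equation}\label{eq:luo}
\big|\,i(T^s_\alpha\lambda,\beta)-|s|\,i(\alpha,\beta)\big|\le i(\lambda,\beta).
\end{equation}
For integral $\lambda$ and $s$, the multicurve $T^s_\alpha\lambda$ is obtained by resolving the crossings of $\lambda$ with $|s|$ parallel copies of $\alpha$, and \eqref{eq:luo} is Luo's triangle inequality for such resolutions \cite[property (g)]{Luo}. The general case follows by homogeneity and continuity.

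\section{Convexity of extremal length}\label{sec:convex}

We prove Theorem~\ref{thm:convex} in two steps. The length contributed by a collar is controlled by plane hyperbolic geometry. The rest is controlled by a compactness argument.

\subsection{Annuli}
For a weighted curve $\lambda$ that crosses $\alpha$, put
\[e_\alpha(x,\lambda)=i(\alpha,\lambda)\,\frac{|\pi_\alpha(x)-\tau_\alpha(\lambda)|}{\sqrt{\im\pi_\alpha(x)}},\]
and put $e_\alpha(x,\lambda)=0$ if $i(\alpha,\lambda)=0$. For a weighted curve that is not supported on $P_x$, formula \eqref{eq:minsky} says that
\begin{equation}\label{eq:minsky2}
\ell_x(\lambda)\asymp\sum_{\alpha\in P_x}e_\alpha(x,\lambda).
\end{equation}

\begin{lemma}\label{lem:annular}
If $m\in[x,y]_k$, then for every curve $\alpha$ and weighted curve $\lambda$,
\[e_\alpha(m,\lambda)\lesssim_k\ell_x(\lambda)+\ell_y(\lambda)+i(\alpha,\lambda).\]
\end{lemma}
\begin{proof}
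We may assume that $\lambda$ crosses $\alpha$. For real $\tau$, the function $\log(|z-\tau|^2/\im z)$ is a multiple of a Busemann function, so it is Lipschitz and convex. The point $\pi_\alpha(m)$ is within $k+O(1)$ of the geodesic from $\pi_\alpha(x)$ to $\pi_\alpha(y)$. Therefore $e_\alpha(m,\lambda)\lesssim_ke_\alpha(x,\lambda)+e_\alpha(y,\lambda)$.

It remains to show that $e_\alpha(x,\lambda)\lesssim\ell_x(\lambda)+i(\alpha,\lambda)$, and likewise for $y$. If $\alpha\in P_x$, this follows from \eqref{eq:minsky2}. Otherwise $\alpha$ crosses some $\beta\in P_x$. Then $\ell_x(\alpha)\ge1/\ell_x(\beta)\gtrsim1$, so $\pi_\alpha(x)=\tau_\alpha(\beta)+O(1)$. Now \eqref{eq:twisting} gives $e_\alpha(x,\lambda)\lesssim i(\beta,\lambda)+i(\alpha,\lambda)$, and $i(\beta,\lambda)\le\ell_x(\beta)\ell_x(\lambda)\lesssim\ell_x(\lambda)$.
\end{proof}

\subsection{The main argument}
\begin{proof}[Proof of Theorem~\ref{thm:convex}]
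The second assertion follows from the first and Kerckhoff's formula. Suppose that the first fails. Then there are $m_n\in[x_n,y_n]_k$ and $\lambda_n\in\ML$ with
\[\ell_{m_n}(\lambda_n)\asymp1,\qquad\ell_{x_n}(\lambda_n)\to0,\qquad\ell_{y_n}(\lambda_n)\to0.\]
After applying mapping classes and passing to a subsequence, we may assume that all the $m_n$ have the same short marking, with pants decomposition $P$. By density, we may assume that $\lambda_n$ is a curve not in $P$, weighted by a number that tends to $0$.

By \eqref{eq:minsky} the numbers $i_\alpha(\lambda_n)$, $\alpha\in P$, are bounded, and we may assume that they converge. Let $\sigma\subset P$ be the set of curves for which the limit is $0$. Lemma~\ref{lem:annular} shows that $e_\alpha(m_n,\lambda_n)\to0$ for $\alpha\in\sigma$. Hence $\sigma\ne P$, by \eqref{eq:minsky2}. For $\alpha\in P\setminus\sigma$, formula \eqref{eq:minsky} shows first that $\Ext_{m_n}(\alpha)$ is bounded away from $0$, and then that $t_\alpha(\lambda_n)$ is bounded.

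Apply a multitwist about $\sigma$ to $\lambda_n$ to obtain $\lambda_n'$ with $|t_\alpha(\lambda_n')|\le i_\alpha(\lambda_n)$ for all $\alpha\in\sigma$. All coordinates of $\lambda_n'$ are now bounded, so we may assume that $\lambda'_n\to\lambda$. The limit $\lambda$ is nonzero, is disjoint from $\sigma$, and contains no curve of $\sigma$. Let $\lambda_0$ be a minimal component of $\lambda$.

\textbf{Case 1: $\lambda_0$ is a curve $\gamma$ with weight $b>0$.} Use Dehn--Thurston coordinates for a pants decomposition containing $\sigma\cup\gamma$. The $\gamma$--coordinates of $\lambda_n$ agree with those of $\lambda'_n$, so they converge to $(0,b)$. Since the weight of $\lambda_n$ tends to $0$, it follows that $\lambda_n$ crosses $\gamma$ for large $n$, and that
\[i(\gamma,\lambda_n)\to0,\qquad i(\gamma,\lambda_n)\,|\tau_\gamma(\lambda_n)|\to b.\]
The curve $\gamma$ either crosses $P$ or lies in $P\setminus\sigma$. In both cases $\Ext_{m_n}(\gamma)$ is bounded away from $0$. As the marking is fixed, the points $\pi_\gamma(m_n)$ stay in a compact set. Thus $e_\gamma(m_n,\lambda_n)$ is bounded away from $0$, which contradicts Lemma~\ref{lem:annular}.

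\textbf{Case 2: $\lambda_0$ fills a nonannular domain $Y$.} The multicurve $\sigma$ does not cut $Y$. So curves in $Y$ or in $\partial Y$ have the same intersection numbers with $\lambda_n$ as with $\lambda'_n$. In particular $i(\partial Y,\lambda_n)\to i(\partial Y,\lambda)=0$. Put $\gamma_n=\pi_Y(x_n)$. By \eqref{eq:surgery} and \eqref{eq:kerckhoff},
\[i(\gamma_n,\lambda'_n)=i(\gamma_n,\lambda_n)\lesssim\ell_{x_n}(\lambda_n)+i(\partial Y,\lambda_n)\longrightarrow0.\]
The numbers $\ell_o(\gamma_n)$ are bounded away from $0$. Hence every accumulation point $\nu$ of $\gamma_n/\ell_o(\gamma_n)$ has $i(\nu,\lambda_0)=0$, and so is supported on $\lambda_0$. By Klarreich's theorem, $\pi_Y(x_n)$ converges to the point $\lambda_0$ of $\partial\C(Y)$. The same is true of $\pi_Y(y_n)$. Since $\pi_Y(m_n)$ stays bounded, we get $(x_n|y_n)^Y_{m_n}\to\infty$, a contradiction.
\end{proof}

From now on $L$ denotes the constant of Theorem~\ref{thm:convex} for $k=2\kappa$, and $c=\log L$.

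\section{Shadows}\label{sec:shadows}

\subsection{Laminations that are short at two points}
\begin{lemma}\label{lem:small}
For all $y,m\in\T$ we have $\mu\{\lambda\in U_y\mid\ell_m(\lambda)\le L\}\lesssim e^{-d(y,m)}$.
\end{lemma}
\begin{proof}
Put $D=d(y,m)$. By \eqref{eq:kerckhoff} there are curves $\beta$ and $\alpha$ with
\[\ell_m(\beta)\le2e^{-D}\ell_y(\beta),\qquad i(\alpha,\beta)\ge\tfrac12\ell_y(\alpha)\ell_y(\beta).\]
Let $X$ be the part of the set in question on which $i(\alpha,\cdot)>0$. Each $\lambda\in X$ has $i(\lambda,\beta)\le2Le^{-D}\ell_y(\beta)$. If $\lambda$ and $T^s_\alpha\lambda$ both lie in $X$, then \eqref{eq:luo} forces $|s|\le8Le^{-D}/\ell_y(\alpha)$. So the sets $T_\alpha^sX$ are disjoint as $s$ ranges over the multiples of $9Le^{-D}/\ell_y(\alpha)$ in $[0,1/\ell_y(\alpha)]$. There are at least $e^D/(9L)$ of these sets. They all lie in $2U_y$, because \eqref{eq:kerckhoff} and \eqref{eq:luo} give $\ell_y(T_\alpha^s\lambda)\le\ell_y(\lambda)+|s|\ell_y(\alpha)$. The lemma now follows from \eqref{eq:unitball}.
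\end{proof}

By Lemmas~\ref{lem:poly} and \ref{lem:small}, for any $x,y\in\T$ and integer $A\ge1$ we have
\[\sum_{\substack{m\in\N\cap I(x,y)\\ d(m,y)\ge A}}\mu\{\lambda\in U_y\mid\ell_m(\lambda)\le L\}\lesssim\sum_{k\ge A}k^\xi e^{-k}.\]
Fix $A$ so large that the left side is always at most $\mu(U_y)/2$.

\begin{definition}[Shadow]
The \emph{shadow} of $y$ seen from $x$ is
\[\Sh_x(y)=\{\lambda\in U_y\mid \ell_m(\lambda)>L\text{ for all }m\in\N\cap I(x,y)\text{ with }d(m,y)\ge A\}.\]
\end{definition}

\begin{lemma}\label{lem:shadow}
We have $\mu(\Sh_x(y))\gtrsim1$. If $\lambda\in\Sh_x(y)$ and $m\in[x,y]_\kappa$, then:
\begin{enumerate}
\item $d(y,\med(m,y,v))<A$ for every $v\in\T$ with $\ell_v(\lambda)\le1$;
\item $d(m,y)\le\log^+\ell_m(\lambda)+A+c$.
\end{enumerate}
\end{lemma}
\begin{proof}
The measure bound follows from the choice of $A$. The net point $z=\med(m,y,v)$ lies in $I(x,y)$ by \eqref{eq:between}. It also lies in $I(y,v)$, so $\ell_z(\lambda)\le L$ by Theorem~\ref{thm:convex}. This proves (1). For (2), use \eqref{eq:flow} to choose $v$ with $d(m,v)=\log^+\ell_m(\lambda)$. Since $z\in I(m,v)$, we have $d(m,z)\le d(m,v)+c$.
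\end{proof}

\subsection{Volumes of balls}
\begin{theorem}\label{thm:volume}
For all $x\in\T$ and $R\ge0$ we have $|\N\cap B(x,R)|\lesssim e^{hR}$.
\end{theorem}
\begin{proof}
If $\Sh_x(y)$ meets $\Sh_x(y')$, then Lemma~\ref{lem:shadow}(1) puts $\med(x,y,y')$ within $A$ of both $y$ and $y'$. So the shadows of net points have bounded overlap. Each has measure $\gtrsim1$. For $y\in B(x,R)$ they all lie in $e^RU_x$, which has measure $\asymp e^{hR}$.
\end{proof}

\subsection{A maximum principle}
Rescaled shadows overlap only when one point lies behind the other.

\begin{lemma}\label{lem:behind}
Suppose that $d(x,y)\le d(x,z)$ and that the cones $\R_{>0}\Sh_x(y)$ and $\R_{>0}\Sh_x(z)$ meet. Then
\begin{equation}\label{eq:behind}
d(x,y)+d(y,z)\le d(x,z)+O(1).
\end{equation}
\end{lemma}
\begin{proof}
Choose $\lambda\in\Sh_x(z)$ and $a\in\R$ with $e^{-a}\lambda\in\Sh_x(y)$. First assume that $a\ge0$. In this case we will not use the hypothesis on distances. Since $\ell_z(e^{-a}\lambda)\le1$, Lemma~\ref{lem:shadow}(1) puts $m=\med(x,y,z)$ within $A$ of $y$. Hence $\ell_m(\lambda)\le e^{a+A}$, and Lemma~\ref{lem:shadow}(2), applied to $\Sh_x(z)$, gives $d(y,z)\le a+O(1)$. Applied to $\Sh_x(y)$ and the point $x$, it gives
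\[d(x,y)\le\log^+\big(e^{-a}\ell_x(\lambda)\big)+O(1)\le\max\{d(x,z)-a,0\}+O(1).\]
If $a\le d(x,z)$, we add the two estimates. Otherwise $d(x,y)$ is bounded, and \eqref{eq:behind} follows from the triangle inequality.

If $a<0$, the case just treated gives $d(x,z)+d(z,y)\le d(x,y)+O(1)$. Then $d(y,z)$ is bounded, and \eqref{eq:behind} holds again.
\end{proof}

For a function $\nu\ge0$ on $\N$, put
\[\mathcal K\nu(x)=\sum_{z\in\N}e^{-hd(x,z)}\nu(z).\]

\begin{proposition}\label{prop:max}
If $\nu\ge0$ has finite support and $\mathcal K\nu\le1$ on that support, then $\mathcal K\nu\lesssim1$ everywhere.
\end{proposition}
\begin{proof}
Fix $x$. Go through the support of $\nu$ in order of distance from $x$, and select a point $y$ if the cone $\R_{>0}\Sh_x(y)$ misses the cones of all previously selected points. For selected $y$, the sets $e^{-d(x,y)}\Sh_x(y)$ are disjoint subsets of $U_x$. Therefore
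\[\sum_{y\text{ selected}}e^{-hd(x,y)}\lesssim1.\]
By Lemma~\ref{lem:behind}, each $z$ in the support satisfies \eqref{eq:behind} for some selected $y$. Hence
\[\mathcal K\nu(x)\lesssim\sum_{y\text{ selected}}e^{-hd(x,y)}\,\mathcal K\nu(y)\lesssim1.\qedhere\]
\end{proof}

\section{The vector-valued distance}\label{sec:vector}

Suppose that $m$ lies between $x$ and $y$. The next lemma says that a third point can be far out toward $x$ in one domain, and far out toward $y$ in another, only if the two domains are orthogonal.

\begin{lemma}\label{lem:orth}
There is $K_0>2E$ with the following property. If $m\in I(x,y)$ and $v\in\T$, and the domains $Y,Z$ satisfy $(x|v)^Y_m\ge K_0$ and $(y|v)^Z_m\ge K_0$, then $Y$ and $Z$ are orthogonal.
\end{lemma}
\begin{proof}
Choose $\delta$ so that $(x|y)^V_m\ge\min\{(x|v)^V_m,(y|v)^V_m\}-\delta$ holds in every domain $V$, and take $K_0>2\kappa+\delta+3E$. Since $(x|y)_m^Z\le2\kappa$, we get
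\begin{equation}\label{eq:smallprod}
(x|v)^Z_m\le2\kappa+\delta.
\end{equation}
In particular $Y\ne Z$. The hypotheses are symmetric under exchanging $(x,Y)$ with $(y,Z)$, and we use this in both of the remaining cases.

Suppose that $Y$ and $Z$ overlap. By Theorem~\ref{thm:hhs}(1) we may assume that $d_Y(m,\partial Z)\le E$. Both $d_Y(m,x)$ and $d_Y(m,v)$ are at least $K_0$, so $\pi_Y(x)$ and $\pi_Y(v)$ are more than $E$ from $\pi_Y(\partial Z)$. Theorem~\ref{thm:hhs}(1) then gives $d_Z(x,v)\le2E$. Thus $(x|y)_m^Z\ge K_0-2E>2\kappa$, a contradiction.

Suppose that $Y$ and $Z$ are nested, say $Y\subsetneq Z$. By Theorem~\ref{thm:hhs}(2), the geodesics from $\pi_Z(m)$ to $\pi_Z(x)$ and to $\pi_Z(v)$ both pass within $E$ of $\pi_Z(\partial Y)$. Together with \eqref{eq:smallprod}, this gives
\[d_Z(m,\partial Y)\le(x|v)^Z_m+2E<K_0-E.\]
A geodesic from $\pi_Z(y)$ to $\pi_Z(v)$ stays at least $K_0$ from $\pi_Z(m)$, and so more than $E$ from $\pi_Z(\partial Y)$. Hence $d_Y(y,v)\le E$. Thus $(x|y)_m^Y\ge K_0-E>2\kappa$, again a contradiction.
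\end{proof}

\begin{definition}[Rank and vector-valued distance]
Put $K=K_0+2\kappa$. For $m,a\in\T$, let $W(m,a)$ be the subsurface filled by the domains $Y$ with $d_Y(m,a)\ge K$, and let $\rk(m,a)=\xi(W(m,a))$. For $1\le j\le\xi$ define
\[r_j(m,x)=\inf\{d(x,a)\mid\rk(m,a)<j\}.\]
\end{definition}

Clearly $d(m,x)\ge r_1(m,x)\ge\dots\ge r_\xi(m,x)\ge0$. Points of rank $0$ are boundedly close to $m$, by Theorem~\ref{thm:hhs}(3), so
\begin{equation}\label{eq:r1}
r_1(m,x)=d(m,x)+O(1).
\end{equation}

\begin{theorem}\label{thm:weyl}
If $m\in I(x,y)$ and $1\le j\le\xi$, then
\[r_j(m,x)+r_{\xi+1-j}(m,y)\le d(x,y)+2c.\]
\end{theorem}
\begin{proof}
Put $D=d(x,y)$. Both terms on the left are at most $D+c$, by Theorem~\ref{thm:convex}. So we may assume that $r_j(m,x)>c$. Take any $t$ with $0\le t<r_j(m,x)-c$, and let $v$ be the point at distance $t$ from $x$ on the Teichm\"uller geodesic from $x$ to $y$. Put
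\[a=\med(x,v,m),\qquad b=\med(y,v,m).\]
Theorem~\ref{thm:convex} gives $d(x,a)\le t+c$ and $d(y,b)\le D-t+c$. The first inequality and the choice of $t$ force $\rk(m,a)\ge j$.

Since $a\in[m,x]_\kappa\cap[m,v]_\kappa$, we have $(x|v)_m^Y\ge d_Y(m,a)-2\kappa$ in every domain $Y$. Likewise $(y|v)_m^Y\ge d_Y(m,b)-2\kappa$. Lemma~\ref{lem:orth} therefore shows that $W(m,b)\subset W(m,a)^\perp$. By \eqref{eq:perp} we get $\rk(m,b)\le\xi-j$, and so
\[r_{\xi+1-j}(m,y)\le d(y,b)\le D-t+c.\]
Now let $t$ increase to $r_j(m,x)-c$.
\end{proof}

\section{Counting with the vector-valued distance}\label{sec:count}

For $s\in[0,\infty)^\xi$ write $|s|=s_1+\dots+s_\xi$. In this section we prove:

\begin{theorem}\label{thm:count}
For all $m\in\T$ and $s\in[0,\infty)^\xi$,
\[\#\{x\in\N\mid r_j(m,x)\le s_j\text{ for all }j\}\lesssim e^{2|s|}.\]
\end{theorem}

\subsection{Moving in a subsurface}
Fix $m$. For a subsurface $W$ and $k\ge0$, put
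\[F_W(k)=\{z\in\T\mid d_V(m,z)\le k\text{ for all domains }V\not\subset W\}.\]
Thus $a\in F_{W(m,a)}(K)$ for every $a$. The triangle inequality shows that
\begin{equation}\label{eq:Fconvex}
z,z'\in F_W(k)\quad\Longrightarrow\quad I(z,z')\subset F_W(3k+4\kappa).
\end{equation}

\begin{lemma}\label{lem:fiber}
As $a$ varies, the number of subsurfaces $W(m,a)$ is bounded independently of $m$. If $W$ is one of them, then any ball of radius $r$ contains $\lesssim_ke^{2\xi(W)r}$ points of $\N\cap F_W(k)$.
\end{lemma}
\begin{proof}
Let $W=W(m,a)$, and let $V$ be a domain cut by $\partial W$. Then $V\not\subset W$, so $d_V(m,a)<K$. Also $V\not\subset W^\perp$, so some domain $Y$ with $d_Y(m,a)\ge K$ is not orthogonal to $V$. Since $V\not\subset Y$, the boundary $\partial Y$ cuts $V$. Now \eqref{eq:boundary} bounds $d_V(m,\partial Y)$. The multicurves $\partial Y$ and $\partial W$ do not cross, so
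\begin{equation}\label{eq:Wshort}
d_V(m,\partial W)\lesssim1\qquad\text{for all $V$ cut by }\partial W.
\end{equation}
By \eqref{eq:nearthin}, the curves of $\partial W$ have bounded hyperbolic length at $m$. The number of curves of bounded length on a hyperbolic surface homeomorphic to $S$ is uniformly bounded. This proves the first assertion.

By \eqref{eq:Wshort} and \eqref{eq:nearthin}, each point of $F_W(k)$ can be moved a distance $O_k(1)$ into $\Thin(\partial W)$. Do this to the points of $F_W(k)$ in the given ball, and consider their coordinates in $\prod_P\T(P)$. If $P$ is not a piece of $W$, the $P$--coordinates form a set of diameter $O_k(1)$. This is immediate if $P$ is an annulus, and otherwise it follows from Theorem~\ref{thm:hhs}(3) for $P$. If $P$ is a piece of $W$, they form a set contained in a ball of radius $r+O_k(1)$, as we check below. Such a ball is covered by $\lesssim_ke^{2\xi(P)r}$ unit balls, by Theorem~\ref{thm:volume} for $P$, or by hyperbolic area if $P$ is an annulus. Multiplying over $P$ and using Theorem~\ref{thm:product}, we cover the original points by $\lesssim_ke^{2\xi(W)r}$ sets of diameter $O_k(1)$, as required.

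To check the claim about the radius, let $x$ be the center of the given ball. By realization, there is $x'\in\Thin(\partial W)$ whose projections to all domains not cut by $\partial W$ are boundedly close to those of $x$. For any $z\in\Thin(\partial W)$, each projection of $x'$ is then boundedly close to that of $x$ or that of $z$. So $x'$ lies in $[x,z]_{k'}$ for a bounded $k'$, and $d(z,x')\le d(z,x)+O(1)$ by Theorem~\ref{thm:convex}. The $P$--coordinate of $x'$ is the required center.
\end{proof}

\subsection{Finishing the count}
We join $m$ to $x$ by a chain of $\xi$ steps. The $j$th step has length at most $s_j-s_{j+1}+O(1)$ and takes place in a subsurface of complexity at most $j$.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Since $r_j$ is nonincreasing in $j$, we may assume that $s_1\ge\dots\ge s_\xi$. Put $s_{\xi+1}=0$. Given $x$ as in the statement, choose for $2\le j\le\xi$ a point $a_j$ with $\rk(m,a_j)<j$ and $d(x,a_j)\le s_j+1$. Put $a_{\xi+1}=x$ and $W_j=W(m,a_j)$. Then $\xi(W_j)<j$ for $2\le j\le\xi+1$. By Lemma~\ref{lem:fiber} there are boundedly many possible tuples $(W_j)$, so it suffices to count the points $x$ that give one tuple.

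Write $z\in F_j$ to mean that $z\in F_{W_j}(k)$ with $k$ bounded in terms of $S$. We will take boundedly many medians. By \eqref{eq:Fconvex}, a median lies in $F_j$ if two of its arguments do. By Theorem~\ref{thm:convex}, a median lies within $c$ of any ball that contains two of its arguments.

Put $q_{\xi+1}=x$, and define $q_j=\med(m,a_j,q_{j+1})$ for $j=\xi,\dots,2$. The point $m$ lies in every $F_i$, so downward induction gives
\[q_j\in F_i\ \text{ for all }i\ge j,\qquad d(x,q_j)\le s_j+O(1).\]

Next we construct points $z_1,\dots,z_{\xi+1}$ such that $z_j$ has these same two properties. By \eqref{eq:r1} we may take $z_1=m$. Given $z_j$, let $v_j$ be the point on the Teichm\"uller geodesic from $x$ to $z_j$ at distance $\min\{s_{j+1},d(x,z_j)\}$ from $x$, and put
\[z_{j+1}=\med(z_j,q_{j+1},v_j)\in\N.\]
The pair $z_j,q_{j+1}$ shows that $z_{j+1}\in F_i$ for $i\ge j+1$. The pair $q_{j+1},v_j$ shows that $d(x,z_{j+1})\le s_{j+1}+O(1)$. The pair $z_j,v_j$ shows that
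\[d(z_j,z_{j+1})\le s_j-s_{j+1}+O(1).\]

Once $z_j$ is known, Lemma~\ref{lem:fiber} leaves $\lesssim e^{2j(s_j-s_{j+1})}$ possibilities for $z_{j+1}$. Once $z_{\xi+1}$ is known, there are boundedly many possibilities for $x$. The theorem follows, since $\sum_{j=1}^\xi j(s_j-s_{j+1})=|s|$.
\end{proof}

\section{The upper bounds}\label{sec:upper}

\subsection{Norms of averages}
Let $\mathcal B_R$ be the operator on functions on $\N$ with kernel $\mathbf 1_{d(x,y)\le R}$.

\begin{theorem}\label{thm:upper}
For $R\ge1$ we have $\|\mathcal B_R\|_{2\to2}\lesssim R^\xi e^{\xi R}$, and $\|\mathcal B_R\|_{p\to p}\lesssim_pe^{hR/p}$ for $1\le p<2$.
\end{theorem}
\begin{proof}
For $m\in\N$ and $s\in\Z_{\ge0}^\xi$, put
\[X_m^s=\{x\in\N\mid m\in[o,x]_\kappa\text{ and }\lfloor r_j(m,x)\rfloor=s_j\text{ for all }j\}.\]
Theorem~\ref{thm:count} gives $|X_m^s|\lesssim e^{2|s|}$. Let $R'=\lceil R+2c\rceil$. Call a pair $(s,t)$ \emph{admissible} if the numbers
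\[u_j=R'-s_j-t_{\xi+1-j}\]
are all nonnegative. Any two of $s,t,u$ determine the third, and $|s|+|t|+|u|=\xi R'$. Applying Theorem~\ref{thm:weyl} to $m=\med(o,x,y)$ shows that
\begin{equation}\label{eq:decomp}
\mathbf 1_{d(x,y)\le R}\le\sum_{(s,t)\text{ admissible}}T_{s,t}(x,y),\qquad T_{s,t}(x,y)=\sum_{m\in\N}\mathbf 1_{X_m^s}(x)\mathbf 1_{X_m^t}(y).
\end{equation}

\textbf{The case $p=2$.} By \eqref{eq:r1} and Lemma~\ref{lem:poly}, each net point lies in $X_m^s$ for $\lesssim R^\xi$ pairs $(m,s)$ with $s_1\le R'$. Let $f,f'\ge0$ and fix $u$. The corresponding terms of \eqref{eq:decomp} contribute to $\langle\mathcal B_Rf,f'\rangle$ at most a constant times
\[\sum_{m,s}e^{|s|+|t|}\,\|f\mathbf 1_{X_m^s}\|_2\,\|f'\mathbf 1_{X_m^t}\|_2\lesssim e^{\xi R'-|u|}R^\xi\|f\|_2\|f'\|_2.\]
Here we applied Cauchy--Schwarz first on each of the sets $X_m^s$ and $X_m^t$, and then to the sum over $(m,s)$, using that $s\mapsto t$ is injective. Summing over $u$ proves the first bound.

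\textbf{The case $p<2$.} Fix an admissible pair and put $n=1+|s|+|u|$. By Lemma~\ref{lem:poly}, each $x$ lies in $X_m^s$ for $\lesssim n^\xi$ points $m$. We claim that each $y$ also lies in $X_m^t$ for $\lesssim n^\xi$ points $m$.

Suppose that $y\in X_m^t\cap X_{m'}^t$, and let $z=\med(o,m,m')$. Both $m$ and $m'$ are within $R'+O(1)$ of $y$, so $z$ is too, by Theorem~\ref{thm:convex}. By \eqref{eq:between} we have $m\in I(z,y)$. Theorem~\ref{thm:weyl} with $j=1$ and \eqref{eq:r1} now give
\[d(m,z)\le R'-t_\xi+O(1)=s_1+u_1+O(1).\]
The same holds for $m'$. So the points $m$ in question form a subset of $\N\cap I(o,y)$ of diameter $\lesssim n$, and the claim follows from Lemma~\ref{lem:poly}.

Regard $T_{s,t}$ as acting on functions of $x$. We have shown that its norm is $\lesssim n^\xi e^{2|t|}$ on $\ell^1$ and $\lesssim n^\xi e^{2|s|}$ on $\ell^\infty$. By interpolation,
\[\|T_{s,t}\|_{p\to p}\lesssim n^\xi e^{2|t|/p+2|s|/p'}=e^{hR'/p}\,n^\xi\,e^{-2|u|/p}\,e^{-2|s|(1/p-1/p')}.\]
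Since $1/p>1/p'$, the sum over $s$ and $u$ is $\lesssim_pe^{hR/p}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norms}]
For bounded $R$, all quantities in the statement are $\asymp1$. For large $R$ we use Observation~\ref{obs:transfer} throughout. The volume estimate follows from Theorem~\ref{thm:volume} and Lemmas~\ref{lem:vol-lower} and \ref{lem:cosets}. So the kernel of $A_R$ is comparable to the symmetric kernel $e^{-hR}\mathbf 1_{d\le R}$, and by duality we may assume that $p\le2$. The upper bounds are Theorem~\ref{thm:upper}. The lower bound for $p=2$ is Theorem~\ref{thm:lower}. For $p<2$ it follows by applying $A_R$ to the indicator function of a unit ball.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rrd}]
Let $\Sigma_k=\{\phi\mid\lceil|\phi|/w\rceil=k\}$. If $w$ is large, the volume estimate gives $|\Sigma_k|\asymp e^{hwk}$. So convolution by $\mathbf 1_{\Sigma_k}$ has norm $\lesssim(1+k)^\xi|\Sigma_k|^{1/2}$, and Cauchy--Schwarz in $k$ gives the stated bound.

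For sharpness, let $f$ be the sum of the functions $e^{-\xi r}\mathbf 1_{|\phi|\le r}$ over the multiples $r$ of $w$ in $[R/2,R]$. Then $\|f\|_2\asymp R^{1/2}$ for large $R$. Theorem~\ref{thm:lower} shows that convolution by $f$ has norm $\gtrsim R^{\xi+1}$.
\end{proof}

\subsection{The maximal inequality}
The last step is the classical passage from a maximum principle to a weak type estimate by means of equilibrium measures; compare \cite{Fug}.

\begin{theorem}\label{thm:weak}
For all nonnegative $f\in\ell^1(\N)$ and $t>0$,
\[\#\{x\in\N\mid\mathcal Kf(x)>t\}\lesssim\|f\|_1/t.\]
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:upper}, the norm $C$ of $\mathcal K$ on $\ell^2(\N)$ satisfies
\[C\lesssim\sum_{k\ge1}e^{-hk}k^\xi e^{\xi k}<\infty.\]
Let $X$ be a finite subset of $\{\mathcal Kf>t\}$. Consider the functional
\[J(\nu)=2\|\nu\|_1-\langle\mathcal K\nu,\nu\rangle\]
on nonnegative functions supported on $X$. Since $\langle\mathcal K\nu,\nu\rangle\ge\|\nu\|_2^2$, it attains its maximum at some $\nu$. Varying one value of $\nu$ at a time shows that $\mathcal K\nu=1$ on the support of $\nu$. Hence
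\[\|\nu\|_1=J(\nu)\ge J(\mathbf 1_X/C)\ge|X|/C.\]
Proposition~\ref{prop:max} gives $\mathcal K\nu\lesssim1$ everywhere. Therefore
\[t|X|/C\le t\|\nu\|_1\le\langle\mathcal Kf,\nu\rangle=\langle f,\mathcal K\nu\rangle\lesssim\|f\|_1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $f\in L^1(\T)$, let $\bar f(z)$ be the integral of $|f|$ over the cell of $z\in\N$. Suppose that $x$ lies in the cell of $\bar x$ and that $R\ge1$. Since $\vol B(x,R)\gtrsim e^{hR}$, we have $A_R|f|(x)\lesssim\mathcal K\bar f(\bar x)$. So Theorem~\ref{thm:weak} shows that $\sup_{R\ge1}A_R|f|$ satisfies the weak type inequality. The supremum over $R<1$ satisfies it by the Vitali covering lemma, because $\vol$ is uniformly doubling at bounded scales (\S\ref{sec:nets}).

On $\Mod(S)$, let $\bar f$ be the pushforward of $|f|$ under the map $\phi\mapsto\bar\phi$ of Observation~\ref{obs:transfer}. Balls of every radius $R>0$ have $\gtrsim e^{hR}$ elements, so $Mf(\phi)\lesssim\mathcal K\bar f(\bar\phi)$. The map is boundedly many to one, and Theorem~\ref{thm:weak} applies again.

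In both cases the $L^p$ bounds follow by Marcinkiewicz interpolation with the trivial bound on $L^\infty$.
\end{proof}

\end{document}
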